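# Moving contact lines with Navier slip and Young's law: well-posedness and stability for every contact angle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a viscous incompressible fluid with surface tension and Navier slip whose free surface meets the wall at a prescribed angle θ. We prove local well-posedness for every θ ∈ (0,π), without smallness of the data, in two and three dimensions. The result covers the Navier–Stokes and Stokes equations, with one or two phases, in a smooth container of any shape. We also prove global existence and exponential convergence near stable equilibria, including spherical caps. To our knowledge, well-posedness was previously known only for θ = π/2, and for two-dimensional Stokes flow with a small angle and small data.

## 1. Introduction

### 1.1 The model

Let $G\subset\mathbb R^d$, $d\in\{2,3\}$, be a bounded smooth domain. Let $\Sigma$ be a smooth compact connected hypersurface with boundary $\Gamma=\Sigma\cap\partial G\neq\emptyset$. Assume that $\Sigma$ meets $\partial G$ transversally and cuts $G$ into two domains, one of which is $\Omega$.

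The fluid occupies $D=\Omega$ (one phase) or $D=G$ (two phases). The wetted wall is $W=\partial D\cap\partial G$. In the one-phase case only the part of $G$ near $\overline\Omega$ matters, so drops on a plane are included.

The density $\rho$, viscosity $\mu>0$ and wall friction $\beta>0$ are constant in each phase. Either $\rho>0$ everywhere (Navier–Stokes) or $\rho\equiv0$ (Stokes). With $\mathbb Du$ the symmetric gradient and $\mathbb T=2\mu\mathbb Du-pI$, the problem is

$$
\begin{aligned}
&\rho(u_t+u\cdot\nabla u)=\operatorname{div}\mathbb T,\quad \operatorname{div}u=0 &&\text{in } D(t)\setminus\Sigma(t),\\
&[\mathbb T]n=-(H+\Psi)n,\quad \text{normal velocity}=u\cdot n &&\text{on }\Sigma(t),\\
&u\cdot n_G=0,\quad (\mathbb Tn_G)_{\rm tan}+\beta u=0&&\text{on }W(t),\\
&\Omega(t)\text{ has opening angle }\theta&&\text{along }\Gamma(t).
\end{aligned}\tag{1.1}
$$

Here $n$ points out of $\Omega(t)$, $H=\operatorname{div}n$, and the surface tension is $1$. The smooth potential $\Psi$ accounts for gravity. With one phase, $[\mathbb T]=\mathbb T$. With two phases, $[\mathbb T]$ is the inner minus the outer stress, and $u$ is continuous across $\Sigma(t)$. The last line is *Young's law*.

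### 1.2 Previous results

* **The right angle.** For $\theta=\pi/2$ one can reflect across the wall. Well-posedness is due to Schweizer [S] in two dimensions, and to Bodea [B] and Watanabe [Wa] in three-dimensional channels and cylinders. Wilke [Wi] treated two phases in a cylinder, including the stability of flat interfaces.
* **Other angles.** The best result is that of Gnann, Knüpfer, Lam, Masmoudi and Sauer [GKLMS]. They prove local well-posedness for one-phase two-dimensional Stokes flow near an infinite wedge. The angle must be sufficiently small. The data must be small and satisfy two compatibility conditions besides Young's law.
* **Contact-line friction.** In a different model, Young's law is replaced by a relaxation law that adds dissipation at the contact line. For that model all angles are covered in two dimensions [GT1, GT2, GTWYZ, Y1]. In three dimensions, Guo, Tice and Yang [GTY] proved a priori decay estimates near equilibrium, without constructing solutions. These works use the additional dissipation, which (1.1) lacks.

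Some singularity is unavoidable in (1.1): the contact line cannot move if $u$ is $C^1$ up to it [FKB].

### 1.3 Spaces and solutions

Take the flow of a vector field tangent to $\partial G$ and transversal to $\Sigma$, and reparametrize each flow line. This gives collar coordinates $(x,z)\in\Sigma\times(-z_0,z_0)$ in which $\Omega=\{z<0\}$, the wall is $\{x\in\Gamma\}$, and Lebesgue measure is $dS\,dz$.

We describe $\Sigma(t)$ as a graph $z=h(t,x)$. In §2 we fix a linear extension $h\mapsto h^e$ supported in the collar. Put $\Phi_h(x,z)=(x,z+h^e(x,z))$, extended by the identity, and $U=u\circ\Phi_h$.

On $G$, $D$ or $\Sigma$, let $H^a$ be the usual Sobolev space for $a\ge0$, and the dual of $H^{-a}$ for $a<0$. Let $\mathcal Z$ be the set of smooth vector fields tangent to both $\partial G$ and $\Sigma$. Define
$$H^a_*=\{f\in H^a: Zf\in H^a\text{ for all }Z\in\mathcal Z\}.$$
The norms are written $\|\cdot\|_a$ and $\|\cdot\|_{a,*}$, the second formed with finitely many generators of $\mathcal Z$. Let $V^a$ and $V^a_*$ be the corresponding spaces of solenoidal fields on $D$ tangent to $W$.

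For small $\delta>0$ put $s=\frac12+\frac\delta4$ and $\varepsilon=\frac{3\delta}4$. A *solution of class $\delta$* on $[0,T]$ is a pair $(u,h)$ such that every $\Phi_{h(t)}$ is a diffeomorphism and the following hold.

1. $U\in H^s(0,T;H_*^{1+\delta})$, $\ \rho U_t\in H^\varepsilon(0,T;H^0_*)$, $\ h\in H^s(0,T;H_*^{3/2+\delta})$ and $h_t\in H^s(0,T;H_*^{1/2+\delta})$.
2. The field $u$ is solenoidal and tangent to the wall. The kinematic condition and Young's law hold pointwise.
3. For a.e. $t$ and every solenoidal $\varphi\in H^1(D(t))$ tangent to the wall,
$$\int_{D(t)}\!\big(\rho(u_t+u\cdot\nabla u)\cdot\varphi+2\mu\,\mathbb Du:\mathbb D\varphi\big)+\int_{W(t)}\!\beta u\cdot\varphi+\langle H+\Psi,\varphi\cdot n\rangle_{\Sigma(t)}=0.\tag{1.2}$$

By Lemma 2.2, $u$ is continuous and $h$ is $C^1$ in $(t,x)$, up to the contact line. The last pairing in (1.2) is defined in §3.2. Identity (1.2) is the usual variational form of the momentum equation and the stress conditions. The pressure is its Lagrange multiplier and lies in $L^2(D(t))$.

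### 1.4 New results

Both theorems hold for every $\theta\in(0,\pi)$, for $d=2,3$, for one or two phases, and for $\rho>0$ or $\rho\equiv0$. When $\rho\equiv0$ no initial velocity is prescribed. Data $(U_0,h_0)$ are *admissible* if $h_0$ satisfies Young's law and $U_0\circ\Phi_{h_0}^{-1}$ is solenoidal and tangent to the wall.

**Theorem 1 (local well-posedness).** *Let $\Sigma$ meet the wall at the angle $\theta$. If $\rho>0$, let $u_0\in V_*^{1+\delta_1}$ for some $\delta_1>0$. For every sufficiently small $\delta>0$ there is $T>0$ such that (1.1) has a unique solution of class $\delta$ on $[0,T]$ with data $(u_0,0)$. The same holds, with the same $T$, for all admissible data near $(u_0,0)$ in $H_*^{1+2\delta}\times H_*^{3/2+2\delta}$. The solution depends Lipschitz continuously on these data.*

Let $E(h)=|\Sigma_h|-\cos\theta\,|\partial\Omega_h\cap\partial G|+\int_{\Omega_h}\Psi$ be the energy of the graph of $h$. Since $|\Omega_h|=|\Omega|+\int_\Sigma h$, equilibria are the critical points of $E$ at fixed $\int h$. We call an equilibrium $\Sigma$ *normally stable* if:

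* $E''(0)\ge0$ on mean-zero functions. Denote its null space there by $\mathcal N$.
* There is a smooth family of smooth equilibria $h_\xi=\xi+O(|\xi|^2)$ with $\int h_\xi=0$, for small $\xi\in\mathcal N$.

The case $\mathcal N=\{0\}$ is strict stability.

**Theorem 2 (global existence and stability).** *Let $\Sigma$ be normally stable and let $\delta>0$ be small. There are $\omega,C>0$ with the following property. If $(U_0,h_0)$ is admissible, $\int h_0=0$, and $\epsilon_0=\|U_0\|_{1+2\delta,*}+\|h_0\|_{3/2+2\delta,*}$ is small enough, then there is a unique global solution. For some $\xi\in\mathcal N$ with $|\xi|\le C\epsilon_0$,*
$$\|U(t)\|_{1+\delta,*}+\|h(t)-h_\xi\|_{3/2+\delta,*}\le C\epsilon_0e^{-\omega t}.$$

**Corollary 3.** *Theorem 2 applies to every spherical cap on a flat wall, with $\Psi=0$. It also applies to every smooth capillary graph in a vessel with vertical side walls, with $\Psi=gx_d$ and $g>0$.*

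We do not treat the unbounded wedge of [GKLMS], and we do not obtain their corner expansions.

### 1.5 Method

The key idea comes from [GTY]: differentiate along the contact line, and use Sobolev embedding only on transversal slices. With one such derivative, $H^{1+\delta}$ becomes an algebra in three dimensions for *every* $\delta>0$. An arbitrarily small gain over the energy space therefore suffices. We obtain that gain from Shneiberg's interpolation theorem, so no corner exponents enter.

We also borrow from [GT1, GT2, GTY] the control of $h$ by a solenoidal test field with prescribed flux. Two further steps handle the fixed angle and large data. Young's law is made linear by a change of unknown (§3.2), and transport along the interface is kept in the linear operator (§4).

## 2. Tangential Sobolev spaces

Let $P_\tau$ be pullback by the flow of $Z\in\mathcal Z$. It is a strongly continuous group on the Hilbert space $H^a$. Hence $Zf\in H^a$ if and only if $\|P_\tau f-f\|_a=O(|\tau|)$. This gives the following principle.

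**(C)** *If $A:H^a\to H^{a'}$ is bounded and $\|P_\tau A-AP_\tau\|=O(|\tau|)$ for each $Z$, then $A:H^a_*\to H^{a'}_*$ is bounded.*

It applies to $\nabla:H^{a+1}\to H^a$ for $a>-\frac12$, to traces, and to the transposes of these maps. It also applies to multiplication by smooth functions, and by $1_\Omega$ when $|a|<\frac12$.

For $d=3$, choose charts near $\Gamma$ with $\partial G=\{x_2=0\}$ and $\Sigma=\{z=0\}$. There $\mathcal Z$ is generated by $\partial_1$, $x_2\partial_2$ and $z\partial_z$. At other points, one or both weights are absent. For $d=2$, omit $x_1$.

Higher-order reflections commute with these generators. The commutator of $x_i\partial_i$ with a Fourier multiplier $\phi(\tau\xi)$, $\phi$ Schwartz, is up to sign the multiplier $(\xi_i\partial_i\phi)(\tau\xi)$. Two consequences follow.

* Smooth functions are dense in $H^a_*$ for $a\ge0$.
* Reflect $h$ across $\Gamma$, apply $e^{z^2\Delta_x}$ in each chart, and patch with cutoffs. This defines $h^e$ with $h^e|_\Sigma=h$ and $\|h^e\|_{a+1/2,*}\lesssim\|h\|_{a,*}$ for $0<a\le2$.

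Put $m=2$ on $G$ or $D$, and $m=1$ on $\Sigma$. This is the dimension of a slice $\{x_1=\text{const}\}$.

**Lemma 2.1.** *Suppose $a_1+a_2+a_3>m/2$, $\ a_i+a_j\ge0$ for $i\ne j$, and $\min a_i\le0$. Then*
$$\Big|\int f_1f_2f_3\Big|\lesssim\big(\|f_1\|_{a_1}\|f_1\|_{a_1,*}\big)^{1/2}\|f_2\|_{a_2}\|f_3\|_{a_3}.$$

*Proof.* Localize. Extend one factor of nonpositive order by zero and the others by reflection. Let $f_{i,N}$ be the Littlewood–Paley pieces. The one-dimensional Agmon inequality gives
$$\|f_{1,N}\|_{L^\infty_{x_1}L^2}\lesssim\|f_{1,N}\|_{L^2}^{1/2}\|\partial_1f_{1,N}\|_{L^2}^{1/2}.$$
For $d=2$ this step is not needed. Now apply Bernstein's inequality on each slice to the factor of lowest frequency:
$$\Big|\int f_{1,N_1}f_{2,N_2}f_{3,N_3}\Big|\lesssim N_{\min}^{m/2}\,\|f_{1,N_1}\|_{L^\infty_{x_1}L^2}\|f_{2,N_2}\|_{L^2}\|f_{3,N_3}\|_{L^2}.$$
The integral vanishes unless the two highest frequencies are comparable. In that case $N_{\min}^{m/2}\prod N_i^{-a_i}\lesssim N_{\min}^{m/2-\sum a_i}$. Sum the two high frequencies by Cauchy–Schwarz and the low one geometrically. ∎

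**Lemma 2.2.** *Let $a_0>m/2$ and $|a|\le a_0$. Then $H^{a_0}_*$ embeds in the continuous functions, and*
$$\|fg\|_a\lesssim\big(\|f\|_{a_0}\|f\|_{a_0,*}\big)^{1/2}\|g\|_a,\qquad \|fg\|_a\lesssim\|f\|_{a_0}\big(\|g\|_a\|g\|_{a,*}\big)^{1/2},\tag{2.1}$$
$$\|fg\|_{a,*}\lesssim\|f\|_{a_0,*}\|g\|_{a,*}.\tag{2.2}$$
*For smooth $\phi$, the map $f\mapsto\phi(\cdot,f)$ is smooth on real, vector-valued $H_*^{a_0}$. Its derivatives are bounded on bounded sets.*

*Proof.* The embedding follows from $\|f_N\|_{L^\infty}\lesssim N^{m/2}\|f_N\|_{L^\infty_{x_1}L^2}$. Lemma 2.1 with the exponents $a_0,a,-a$ gives (2.1). The Leibniz rule then gives (2.2).

In particular $H^{a_0}_*$ is a Banach algebra, so it contains $e_\xi=e^{i\xi\cdot f}$. The usual tame estimate in $H^{a_0}\cap L^\infty$ gives $\|e_{2\xi}\|_{a_0}\le C\|e_\xi\|_{a_0}$. Hence $\|e_\xi\|_{a_0}$ grows polynomially in $\xi$. By (2.1),
$$\|Ze_\xi\|_{a_0}\lesssim|\xi|\,\|f\|_{a_0,*}\big(\|e_\xi\|_{a_0}\|e_\xi\|_{a_0,*}\big)^{1/2},$$
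so $\|e_\xi\|_{a_0,*}$ grows polynomially too. Cut $\phi$ off for large values of its second argument, and use Fourier inversion in that argument. ∎

## 3. Solenoidal fields and the capillary operator

### 3.1 Solenoidal fields

Precisely, $V^0$ consists of the $v\in L^2(D)$ with $\int v\cdot\nabla q=0$ for all $q\in H^1(D)$ vanishing on $\partial D\cap G$. Further, $V^a=V^0\cap H^a$. Write $\gamma v=v\cdot n|_\Sigma=v^z|_{z=0}$. This function has mean zero.

**Lemma 3.1.**

(a) *There is a self-adjoint $\Lambda\ge1$ on $V^0$ with $V^a=\operatorname{dom}\Lambda^a$ for $0\le a\le2$.*

(b) *For $1\le a\le2$, each $v\in V^a_*$ is a limit in $H^a_*$ of fields that are smooth, solenoidal and tangent to $\partial G$ in a neighbourhood of $\overline D$ in $\overline G$.*

(c) *Each mean-zero $\psi\in H^{1/2}(\Sigma)$ has a lift $w\in V^1$ with $\gamma w=\psi$, $\ \|w\|_1\lesssim\|\psi\|_{1/2}$ and $\|w\|_0\lesssim\|\psi\|_0$. The lift is smooth if $\psi$ is a finite sum of Neumann eigenfunctions.*

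*Proof.* The Leray projection $\mathbb P$ of the smooth domain $G$ is bounded on $H^a$. It is also bounded on $H^a_*$ by (C), because pullback changes the coefficients of the Neumann problem by $O(\tau)$. This proves (a) and (b) when $D=G$.

Let $D=\Omega$. Choose $c_1,c_2,c_3$ with $\sum_jc_j(-1/j)^i=1$ for $i=0,1,2$. Extend $v$ to $z>0$ by
$$\tilde v(x,z)=\sum_jc_j\big(-j^{-1}v^x,\ v^z\big)(x,-z/j).$$
This extension is bounded on $H^a$ and $H^a_*$ for $0\le a\le2$. For $q$ supported in the collar,
$$\int\tilde v\cdot\nabla q=\int_\Omega v\cdot\nabla\Big(q-\sum_jc_jq(x,-jz)\Big).$$
The bracket vanishes on $\Sigma$. So $\tilde v$ is solenoidal and tangent to the wall whenever $v$ is.

Take a cutoff $\chi$ equal to $1$ near $\overline\Omega$ and supported where $\tilde v$ is defined. Take a smooth $\chi_0$ of integral $1$ supported away from $\overline\Omega$. Let $p_v$ solve
$$\Delta p_v=\nabla\chi\cdot\tilde v-\chi_0\textstyle\int\nabla\chi\cdot\tilde v\ \text{ in }G,\qquad\partial_np_v=0\ \text{ on }\partial G.$$
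Then $p_v$ is harmonic and smooth near $\overline\Omega$. The map
$$v\mapsto\big(\mathbb P(\chi\tilde v)+\nabla p_v\big)\big|_\Omega$$
is a bounded projection of $H^a(\Omega)$ onto $V^a$, for all $0\le a\le2$. Hence $V^2$ is dense in $V^0$ and $V^a=[V^0,V^2]_{a/2}$, which is (a). For (b), approximate $\chi\tilde v$ by smooth fields in this formula and keep $\nabla p_v$ fixed.

For (c) we use a variant of the collar lift in [GTY, Appendix A]. Expand $\psi=\sum\psi_j\phi_j$ in Neumann eigenfunctions, $-\Delta_\Sigma\phi_j=t_j^2\phi_j$, with $t_j\ge t_1>0$. Take $\chi_1\in C_c^\infty(-t_1z_0,t_1z_0)$ with $\chi_1(0)=1$, and put
$$w=\sum_j\psi_j\big(t_j^{-1}\chi_1'(t_jz)\nabla\phi_j,\ \chi_1(t_jz)\phi_j\big).$$
This field is solenoidal, is tangent to the wall, and has flux $\psi$. Orthogonality and $H^2$ regularity on $\Sigma$ give $\|w\|_0^2\lesssim\sum t_j^{-1}|\psi_j|^2$ and $\|w\|_1^2\lesssim\sum t_j|\psi_j|^2$. ∎

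### 3.2 Making Young's law linear

Write the wetting term as the integral of a divergence over $\Sigma$. Then
$$E(h)=\text{const}+\int_\Sigma F(x,h,\nabla h),$$
where $F(x,h,p)$ is smooth and $F_{pp}>0$. Let $\nu$ be the outer conormal of $\Gamma$. By the first variation formula, $F_h-\operatorname{div}F_p=H+\Psi$. Moreover $F_p\cdot\nu$ is a positive multiple of $\cos\theta_h-\cos\theta$, where $\theta_h$ is the contact angle of the graph.

Let $0<\sigma\le\frac14$, and let $h\in H_*^{3/2+\sigma}$ satisfy Young's law. Then $E'(h)=F_h-\operatorname{div}F_p\in H^{-1/2+\sigma}$. The last term in (1.2) means $E'(h)$ applied to the density of $\varphi\cdot n\,dS_{\Sigma(t)}$ with respect to $dS$.

Fix $c$ so large that
$$k(h,\psi)=E''(0)(h,\psi)+c\int h\psi$$
is coercive on $H^1(\Sigma)$. Define the elliptic operator $L$ and its conormal operator $B$ by
$$k(h,\psi)=\langle Lh,\psi\rangle+\int_\Gamma (Bh)\psi.$$
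By density this holds for all $h\in H^{3/2+\sigma}$.

Let $K$ be the self-adjoint operator of $k$, and let $\mathcal H^a$ be its Hilbert scale, with norm $\|K^{a/2}h\|_0$. By $H^2$ regularity and interpolation, $\mathcal H^a=H^a$ for $|a|\le1$, and $\mathcal H^a\subset H^a$ for $1\le a\le2$. Also $B=0$ on $\mathcal H^{3/2+\sigma}$. The form $k$ extends to $\mathcal H^{1+a}\times\mathcal H^{1-a}$.

For $R=(R_0,R')$ define $SR$ by $k(SR,\psi)=\langle R_0,\psi\rangle+\langle R',\nabla\psi\rangle$.

**Lemma 3.2.** *For $-\frac12<a\le1$, $S$ maps $H^a$ to $H^{a+1}$ and $H^a_*$ to $H^{a+1}_*$. For $a>\frac12$ we have $BSR=R'\cdot\nu$.*

*Proof.* For $0\le a\le1$, interpolate between Lax–Milgram and $H^2$ regularity. For $a<0$, the functional is bounded on $H^{1-a}\supset\mathcal H^{1-a}$, so $SR\in\mathcal H^{1+a}=H^{1+a}$. In that case the defining identity holds for all $\psi\in H^{1-a}$ by density.

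Pull the identity back by a flow. With $y=SR$ we get
$$P_\tau y=S\big(P_\tau R+O(\tau)P_\tau(R,y,\nabla y)\big),$$
where $O(\tau)$ denotes smooth coefficients. So (C) applies. The boundary identity follows by density from smooth $R$. ∎

Let $F'$ and $F''$ denote derivatives in $(h,p)$, and set
$$Q(h)=S\big(F'(x,h,\nabla h)-F''(x,0,0)(h,\nabla h)\big).$$
Then
$$E'(h)\psi=k(h+Q(h),\psi)-c\int h\psi,\qquad\text{Young's law}\iff B(h+Q(h))=0.\tag{3.1}$$
Lemmas 2.2 and 3.2, the latter with $a=\pm\frac12+\sigma$, give the following.

**(Q)** *Near $0$, $Q$ is a smooth map of $H_*^{3/2+\sigma}$ into itself, and $Q'(0)=0$. The operator $Q'(h)$ extends to $H_*^{1/2+\sigma}$. As an operator on that space it depends smoothly on $h\in H_*^{3/2+\sigma/2}$.*

## 4. The resolvent problem

We use Shneiberg's theorem [Sh], in the quantitative form of [ABES, Theorem A.1]:

> Let $X^\sigma,Y^\sigma$, $|\sigma|\le\delta_1$, be complex interpolation scales. Let $\mathcal L:X^\sigma\to Y^\sigma$ have norm at most $C$ for all these $\sigma$, and an inverse of norm at most $C$ for $\sigma=0$. Then $\mathcal L$ is invertible for $|\sigma|\le\sigma_0$. Both $\sigma_0>0$ and a bound for the inverse depend only on $C$ and $\delta_1$.

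Put $(v,w)_\rho=\int_D\rho v\cdot w$ and
$$\mathfrak a(v,w)=\int_D2\mu\,\mathbb Dv:\mathbb Dw+\int_W\beta v\cdot w.$$
All forms are extended sesquilinearly. The form $\mathfrak a$ is bounded on $H^{1+\sigma}\times H^{1-\sigma}$ for $|\sigma|\le\frac14$. It is coercive on $V^1$ by Korn's inequality, since a rigid motion vanishing on $W$ is zero.

By Shneiberg's theorem there is $\sigma_1\in(0,\frac14]$ such that, for $0\le\sigma\le\sigma_1$, the solution $v\in V^1$ of $\mathfrak a(v,\cdot)=f$ satisfies $\|v\|_{1+\sigma}\lesssim\|f\|_{-1+\sigma}$. Difference quotients, as in Step 4 below, then give
$$\|v\|_{1+\sigma,*}\lesssim\|f\|_{-1+\sigma,*}.\tag{4.1}$$

Fix $0<\delta_1\le\sigma_1$. Let $b$ be a smooth real vector field on $\Sigma$, tangent to $\Gamma$, with $\|b\|_{1/2+\delta_1,*}\le b_0$. Consider
$$
\begin{aligned}
\lambda(v,w)_\rho+\mathfrak a(v,w)+k(h+y,\gamma w)&=\langle f,w\rangle+(\ell,w)_\rho\qquad(w\in V^2),\\
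\lambda h+b\cdot\nabla h-\gamma v&=g.
\end{aligned}\tag{4.2}
$$

**Proposition 4.1.** *There are $\sigma_0\in(0,\delta_1]$ and $\lambda_0\ge1$ with the following property. Let $0<\sigma\le\sigma_0$, $\ \operatorname{Re}\lambda\ge0$ and $|\lambda|\ge\lambda_0$. Whenever the right side of (4.3) is finite, (4.2) has a unique solution in $V^1\times H^{3/2}$. It satisfies $B(h+y)=0$ and*
$$
\begin{aligned}
&\|v\|_{1+\sigma}+|\lambda|^{\frac{1+\sigma}2}\|\rho v\|_0+\|h\|_{\frac32+\sigma}+|\lambda|\|h\|_{\frac12+\sigma}\\
&\qquad\le C\Big(\|f\|_{-1+\sigma}+|\lambda|^{-\frac{1-\sigma}2}\|\ell\|_0+\|g\|_{\frac12+\sigma}+\|y\|_{\frac32+\sigma}+|\lambda|\|y\|_{\frac12+\sigma}\Big).
\end{aligned}\tag{4.3}
$$
*The same estimate holds with all norms starred. The constants $\sigma_0,\lambda_0,C$ depend on $b$ only through $b_0$.*

*Proof.* Give $V^a$ the norm $\|(\Lambda^2+|\lambda|\max\rho)^{a/2}v\|_0$ and call the result $V^a_\lambda$. Put
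$$X^\sigma=V_\lambda^{1+\sigma}\times\mathcal H^{3/2+\sigma},\qquad Y^\sigma=(V_\lambda^{1-\sigma})'\times\mathcal H^{1/2+\sigma},$$
where the second factor of $X^\sigma$ has the norm $\|(K^{1/2}+|\lambda|)h\|_{\mathcal H^{1/2+\sigma}}$. These are exact interpolation scales.

For $y=0$, the left side of (4.2) defines an operator $\mathcal L:X^\sigma\to Y^\sigma$. It is bounded uniformly for $|\sigma|\le\delta_1$ and $|\lambda|\ge1$. For the term $b\cdot\nabla h$ this follows from (2.1).

*Step 1: a priori estimate at $\sigma=0$.* For smooth $h$, differentiate $k(P_\tau h,P_\tau h)$ along the flow of $b$, after changing variables. This shows that $2\operatorname{Re}k(h,b\cdot\nabla h)$ is the integral of an expression with smooth coefficients, linear in $(b,\nabla b)$ and quadratic in $(h,\nabla h)$. Apply Lemma 2.1 with the exponents $-\frac12+\delta_1,\ \frac12-\frac{\delta_1}4,\ \frac12-\frac{\delta_1}4$. By density and interpolation,
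$$|\operatorname{Re}k(h,b\cdot\nabla h)|\lesssim\|h\|^2_{3/2-\delta_1/4}\lesssim|\lambda|^{-\delta_1/2}\|(v,h)\|_{X^0}^2.\tag{4.4}$$

Let $\mathcal L(v,h)=(f,g)$ with $\|(v,h)\|_{X^0}=1$. Note that $|\lambda|\|h\|_1^2\lesssim1$. Put $\kappa=\|(f,g)\|_{Y^0}+|\lambda|^{-\delta_1/2}$, and assume $\kappa\le1$. Testing with $w=v$ and using the second equation gives
$$\lambda\|v\|_\rho^2+\mathfrak a(v,v)+\bar\lambda k(h,h)=\langle f,v\rangle+k(h,g)-k(h,b\cdot\nabla h).$$
We estimate the four parts of the norm in turn.

* The real part and (4.4) give $\|v\|_1^2\lesssim\kappa$.
* The first equation alone gives $|\lambda|\|v\|_\rho^2\le\mathfrak a(v,v)+|k(h,\gamma v)|+|\langle f,v\rangle|\lesssim\kappa^{1/2}$. Thus $\|v\|_{V^1_\lambda}\lesssim\kappa^{1/4}$.
* Let $w$ be the lift of $K^{1/2}h$ minus its mean. Then $\|w\|_{V^1_\lambda}\lesssim\|h\|_{\mathcal H^{3/2}}+|\lambda|^{1/2}\|h\|_1\lesssim1$. Also $k(h,\gamma w)=\|h\|^2_{\mathcal H^{3/2}}+O(\|h\|_1^2)$. Testing with $w$ gives $\|h\|^2_{\mathcal H^{3/2}}\lesssim\kappa^{1/4}$.
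* The second equation now gives $|\lambda|\|h\|_{1/2}\lesssim\kappa^{1/8}$.

Hence $1\lesssim\kappa^{1/8}$. For $\lambda_0$ large this bounds $\|(f,g)\|_{Y^0}$ from below.

*Step 2: solvability at $\sigma=0$.* We first record a regularity fact. Suppose $(v,h)\in V^1\times H^1$ satisfies the first equation of (4.2), with $y=0$ and right side in $(V^1)'$. Testing with smooth lifts, and treating constants separately, gives $|k(h,\psi)|\le C\|\psi\|_{1/2}$ on $H^1$. So $h\in\mathcal H^{3/2}$, and the equation extends to all $w\in V^1$. Together with Step 1, this proves the asserted uniqueness.

By Step 1 and the method of continuity, it suffices to prove that $\mathcal L$ has dense range when $b=0$ and $\lambda$ is real. Let $g\in H^1$ and substitute $h=(\gamma v+g)/\lambda$. Lax–Milgram on $\{v\in V^1:\gamma v\in H^1\}$ gives a solution. By the preceding fact it lies in $X^0$.

*Step 3: $\sigma>0$.* Shneiberg's theorem gives (4.3) for $y=0$, with $h\in\mathcal H^{3/2+\sigma}$. For general $y$, use $h+y$ as the unknown. This replaces $g$ by $g+\lambda y+b\cdot\nabla y$.

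*Step 4: tangential derivatives.* Let $\phi_\tau$ be the flow of $Z\in\mathcal Z$. Pull back scalars by $P_\tau$. Pull back $v$ and $w$ by the Piola map
$$\tilde P_\tau v=(\det D\phi_\tau)(D\phi_\tau)^{-1}P_\tau v=(I+O(\tau))P_\tau v.$$
This map preserves $V^a$ and satisfies $\gamma\tilde P_\tau=(1+O(\tau))P_\tau\gamma$. The coefficients $\rho,\mu,\beta$ are invariant under the flow.

Let $N$ and $\mathcal D$ be the left side and the bracket in (4.3), and let $N_*,\mathcal D_*$ be their starred versions. The pair $(\tilde P_\tau v,P_\tau h)$ solves (4.2) with the pulled-back data and the following additional data.

* The errors in $\mathfrak a$, in $(\cdot,\cdot)_\rho$ and in $\gamma v$ contribute to $f$, $\ell$ and $g$ respectively. Their size in the norm $\mathcal D$ is $O(\tau)N$.
* The error in the capillary term is $k(SR,\gamma w)$, with $R=O(\tau)P_\tau(h+y,\nabla(h+y))$. It contributes $SR$ to $y$. By Lemma 3.2 with $a=\pm\frac12+\sigma$, its size is $O(\tau)(N+\mathcal D)$.
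* The transport term contributes $(b-\phi_\tau^*b)\cdot\nabla P_\tau h$ to $g$.

Subtract the original equations, apply (4.3), divide by $\tau$ and let $\tau\to0$. Since $b$ is smooth, we obtain $N_*<\infty$ and
$$N_*\lesssim\mathcal D_*+\sum_Z\|[Z,b]\cdot\nabla h\|_{1/2+\sigma}.$$
We have $\|[Z,b]\|_{1/2+\delta_1}\lesssim b_0$. By the second estimate in (2.1), the sum is $\lesssim b_0(NN_*)^{1/2}$. Young's inequality finishes the proof. ∎

## 5. The linear evolution

Fix $0<\delta\le\sigma_0/2$, with $s$ and $\varepsilon$ as in §1.3. For $0<T\le1$ define
$$[f]_X^2=\int_0^T\!\!\int_0^T\frac{\|f(t)-f(t')\|_X^2}{|t-t'|^{1+2s}}\,dt\,dt',\qquad\|f\|_{\mathbf H^a}=\|f(0)\|_{a+2\delta,*}+[f]_{H_*^{a+\delta}},$$
and $\|\ell\|_{\mathbf L}=\|1_{(0,T)}\ell\|_{H^\varepsilon(\mathbb R;H^0_*)}$. The following facts hold with constants independent of $T$.

**(T1)** We have $\sup\|f-f(0)\|_X\lesssim[f]_X$. If $f(0)=0$, then reflection about $T$ and extension by zero give a function of $H^s(\mathbb R;X)$ norm $\lesssim[f]_X$. These are the fractional Sobolev and Hardy inequalities, rescaled.

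**(T2)** For operator-valued $A$ we have $[Af]\le\sup\|A\|\,[f]+[A]\sup\|f\|$. Also $[\phi(f)]\le\operatorname{Lip}(\phi)[f]$. Differences $\phi(f_1)-\phi(f_2)$ are estimated by taking $A=\int_0^1\phi'(f_2+r(f_1-f_2))\,dr$.

**(T3)** We have $\|A\ell\|_{\mathbf L}\lesssim(\sup\|A\|+[A])\|\ell\|_{\mathbf L}$ and $\|f\|_{\mathbf L}\lesssim T^{1/2-\varepsilon}(\sup\|f\|_{0,*}+[f]_{H^0_*})$.

To prove (T3), extend $A-A(0)$ as in (T1). Interpolation between $L^2$ and $L^\infty$ gives
$$\|A(\cdot+\tau)-A\|_{L^{1/\varepsilon}}\lesssim|\tau|^{2s\varepsilon}(\sup\|A\|+[A]).$$
Insert this in the Gagliardo seminorm of $A\ell$, using $H^\varepsilon\subset L^{2/(1-2\varepsilon)}$ and $2s\varepsilon>\varepsilon$. The second bound follows in the same way from $\|1_{(0,T)}\|_{H^\varepsilon}\lesssim T^{1/2-\varepsilon}$.

For $v$ with values in $V^1$, put
$$
\begin{aligned}
\|(v,h)\|_{\mathbb E}&=\|v\|_{\mathbf H^1}+\|\rho v_t\|_{\mathbf L}+\|h\|_{\mathbf H^{3/2}}+\|h_t\|_{\mathbf H^{1/2}},\\
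\|(f,\ell,g,y)\|_{\mathbb F}&=\|f\|_{\mathbf H^{-1}}+\|\ell\|_{\mathbf L}+\|g\|_{\mathbf H^{1/2}}+\|y\|_{\mathbf H^{3/2}}+\|y_t\|_{\mathbf H^{1/2}}.
\end{aligned}
$$
Consider
$$
\begin{aligned}
(v_t,w)_\rho+\mathfrak a(v,w)+k(h+y,\gamma w)&=\langle f,w\rangle+(\ell,w)_\rho\qquad(w\in V^2),\\
h_t+b\cdot\nabla h-\gamma v&=g,
\end{aligned}\tag{5.1}
$$
with $h(0)=h_0$ and, if $\rho>0$, with $v(0)=v_0\in V_*^{1+2\delta}$.

**Proposition 5.1.** *If $B(h_0+y(0))=0$, then (5.1) has a unique solution in $\mathbb E$. It satisfies $B(h+y)=0$ and*
$$\|(v,h)\|_{\mathbb E}\le C_0\big(\|(f,\ell,g,y)\|_{\mathbb F}+\|h_0\|_{3/2+2\delta,*}+\|v_0\|_{1+2\delta,*}\big).$$
*The last term is omitted if $\rho\equiv0$. The constant $C_0$ is independent of $T$ and depends on $b$ only through $b_0$.*

*Proof. Reductions.* Passing to $h+y$, we may assume $y=0$ and $Bh_0=0$. Then $k(h_0,\gamma\,\cdot)=\langle Lh_0,\gamma\,\cdot\rangle$ lies in $H_*^{-1+2\delta}$. If $\rho\equiv0$, define $v_0$ by the first equation at $t=0$; it lies in $V_*^{1+2\delta}$ by (4.1).

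Subtracting $e^{-t}(v_0,h_0)$, we may assume that the initial values vanish. If $\rho\equiv0$, the new $f(0)$ annihilates $V^1$, so we may also assume $f(0)=0$. Split the data into $e^{-t}(f(0),g(0))$ and a remainder in which $f$ and $g$ vanish at $t=0$. Solve each part by the Laplace transform on $\operatorname{Re}\lambda\ge\lambda_0$.

*The remainder.* Extend $f,g$ by (T1), and $\ell$ by zero. Multiply the starred estimate (4.3), with $\sigma=\delta$, by $|\lambda|^s$. Note that
$$s-\tfrac{1-\delta}2=\varepsilon,\qquad s+\tfrac{1+\delta}2=1+\varepsilon.$$
The Plancherel and Paley–Wiener theorems give a solution supported in $t\ge0$, with the required bounds on $v$, $\rho v_t$ and $h$.

*The exponential part.* Its transform is $O(|\lambda|^{-1})$ at the level $\sigma=2\delta$. Apply (4.3) at that level and interpolate. This gives $\|\hat h\|_{3/2+\delta,*}\lesssim|\lambda|^{-1-\delta}$. If $\rho>0$, it also gives
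$$\|\hat v\|_{1+\delta,*}+|\lambda|^{\frac{1+\delta}2}\|\hat v\|_{0,*}\lesssim|\lambda|^{-1-\delta/2}.$$
If $\rho\equiv0$, then $\mathfrak a(\hat v,\cdot)=-\langle L\hat h,\gamma\,\cdot\rangle$, so (4.1) gives $\|\hat v\|_{1+\delta,*}\lesssim|\lambda|^{-1-\delta}$. Since $s-1-\frac\delta2<-\frac12$, these bounds are square integrable on vertical lines after multiplication by $|\lambda|^s$.

In both cases $v$ and $h$ vanish at $t=0$, because $s>\frac12$. The bound on $h_t$ follows from the second equation.

*Uniqueness.* For zero data, the regularity fact in Step 2 of Proposition 4.1 gives $h\in L^2(0,T;\mathcal H^{3/2})$. So we may test with $v$:
$$\tfrac12\tfrac d{dt}\big(\|v\|_\rho^2+k(h,h)\big)+\mathfrak a(v,v)=-k(h,b\cdot\nabla h)\le C\|b\|_{C^1}\|h\|_1^2.$$
Gronwall's lemma gives $h=0$ and $v=0$. ∎

## 6. Proof of Theorem 1

We may assume $\delta_1\le\sigma_1$. If $\rho\equiv0$, define $u_0$ by $\mathfrak a(u_0,w)=-E'(0)\gamma w$. By Young's law $E'(0)$ is a smooth function, so $u_0\in V_*^{1+\delta_1}$ by (4.1).

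By Lemma 3.1(b), choose a smooth solenoidal $u^\sharp$, tangent to the wall, with
$$\|u_0-u^\sharp\|_{1+\delta_1,*}\le\eta\le1.$$
Let $b=u^{\sharp,x}|_{z=0}$, which is tangent to $\Gamma$. The bound $b_0$ can be chosen independently of $\eta$. Hence so can $\sigma_0$ and $C_0$. Constants that depend on $u^\sharp$ are written $C^\sharp$.

### 6.1 The equations on the fixed domain

Let $\Phi=\Phi_h$, $\ J=\det D\Phi$ and $M=J^{-1}D\Phi$. For small $h\in H_*^{3/2+\delta}$, the map $\Phi$ is a $C^1$ diffeomorphism, and $M^{\pm1}\in H_*^{1+\delta}$ are multipliers on $H^1$.

The Piola transform $\varphi\circ\Phi=Mw$ therefore identifies $V^1$ with the test fields in (1.2). The flux density of $\varphi$ through $\Sigma(t)$ is $\gamma w$. Write
$$U=u^\sharp\circ\Phi+Mv,\qquad v\in V^1.$$
Let $\mathfrak a_h$ be the pullback of the viscous and friction terms. By (3.1), problem (1.1) is equivalent to (5.1) together with $B(h+y)=0$, where
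$$
\begin{aligned}
y&=Q(h),\\
g&=u^{\sharp,z}(x,h)-\big(u^{\sharp,x}(x,h)-b\big)\cdot\nabla h,\\
\langle f,w\rangle&=\underbrace{\mathfrak a(v,w)-\mathfrak a_h(Mv,Mw)}_{\langle A(h)v,w\rangle}\ \underbrace{-\,\mathfrak a_h(u^\sharp\circ\Phi,Mw)+c\textstyle\int h\,\gamma w}_{\langle f^\sharp(h),w\rangle},\\
\ell&=(I-JM^TM)v_t-\underbrace{JM^T\big(M_tv+(\nabla u^\sharp\circ\Phi)\Phi_t+\nabla U\,D\Phi^{-1}(U-\Phi_t)\big)}_{\ell^\sharp(v,h,h_t)}.
\end{aligned}\tag{6.1}
$$
The term $\ell$ is omitted if $\rho\equiv0$.

Let $\sigma\in\{\delta,2\delta\}$. The coefficients $J$, $M$, $D\Phi^{-1}$ and those of $\mathfrak a_h$ are smooth functions of the point and of $(h^e,\nabla h^e)$. Lemma 2.2 and (C) give the following, for $h$ near $0$.

1. The map $(U,h)\mapsto\mathfrak a_h(U,M\,\cdot)$ is smooth from $H_*^{1+\sigma}\times H_*^{3/2+\sigma/2}$ to $H_*^{-1+\sigma}$. Indeed, one multiplies $\nabla U$ by coefficients in $H^\sigma_*$, applies the transposed gradient, and multiplies by $M^T$ in $H^{-1+\sigma}_*$. Both multiplications are covered by (2.2) with $a_0=1+\sigma/2$. The friction term is treated in the same way, using the trace.
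2. Hence $A(h):H_*^{1+\sigma}\to H_*^{-1+\sigma}$ is smooth in $h\in H_*^{3/2+\sigma}$. It vanishes at $h=0$ and does not involve $u^\sharp$.
3. The terms $f^\sharp(h)\in H_*^{-1+\sigma}$ and $u^{\sharp,z}(x,h)\in H_*^{1/2+\sigma}$ are smooth functions of $h$ in the weaker space $H_*^{3/2+\sigma/2}$.
4. The remaining part of $g$ is smooth from $H_*^{3/2+\sigma}$ to $H_*^{1/2+\sigma}$, and vanishes to second order at $h=0$.
5. The term $\ell^\sharp$ is smooth from $H_*^{1+\sigma}\times H_*^{3/2+\sigma}\times H_*^{1/2+\sigma}$ to $H^0_*$.

By these facts, (Q) and (T1)–(T3), formula (6.1) defines a locally Lipschitz map $\mathcal R$ from $\{\zeta=(v,h)\in\mathbb E: h\text{ small}\}$ to $\mathbb F$, uniformly in $T$.

### 6.2 The contraction

Let $\zeta^1=(v^1,h^1)$ solve (5.1) on $[0,1]$ with the constant data $\mathcal R(0)$, with $h^1(0)=0$, and with $v^1(0)=u_0-u^\sharp$. When $\rho\equiv0$ the last condition holds automatically. Below, $o(1)$ refers to $T\to0$ with $u^\sharp$ fixed.

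The seminorms $[\,\cdot\,]$ and the $\mathbf L$ norm of a fixed function tend to $0$ with $T$. Hence
$$\|v^1\|_{\mathbf H^1}\le C\eta+o(1),\qquad\|h^1\|_{\mathbf H^{3/2}}+\|\rho v^1_t\|_{\mathbf L}=o(1).$$
The functions $f,g,y,y_t$ of $\mathcal R(\zeta^1)$ and of $\mathcal R(0)$ agree at $t=0$, because $A(0)=0$ and $Q'(0)=0$. So
$$\|\mathcal R(\zeta^1)-\mathcal R(0)\|_{\mathbb F}=o(1).\tag{6.2}$$

Given admissible data, put $v_0=M_{h_0}^{-1}(U_0-u^\sharp\circ\Phi_{h_0})$ and
$$\mathfrak B=\{\zeta\in\mathbb E:\ \|\zeta-\zeta^1\|_{\mathbb E}\le r,\ h(0)=h_0\}.$$
For $\zeta,\zeta'\in\mathfrak B$, the bound on time derivatives gives $[h-h']_{H_*^{1/2+\delta}}\lesssim T^{3/2-s}\|\zeta-\zeta'\|_{\mathbb E}$. By interpolation,
$$[h-h']_{H_*^{3/2+\delta/2}}\lesssim T^{\delta/4}\|\zeta-\zeta'\|_{\mathbb E}.\tag{6.3}$$
The terms of $\mathcal R$ therefore have the following Lipschitz constants on $\mathfrak B$.

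| Term | Lipschitz constant | Reason |
|---|---|---|
| $A(h)v$ | $C(\eta+r+o(1))$ | fact 2 |
| $f^\sharp(h)$ and $u^{\sharp,z}(x,h)$ | $C^\sharp T^{\delta/4}$ | fact 3, (6.3) |
| the rest of $g$, and $y$ | $C^\sharp(r+o(1))$ | fact 4, (Q) |
| $y_t=Q'(h)h_t$ | $C^\sharp(r+o(1))$ | (Q), (6.3) |
| $(I-JM^TM)v_t$ | $C(r+o(1))$ | (T3) |
| $\ell^\sharp$ | $C^\sharp T^{1/2-\varepsilon}$ | fact 5, (T3) |

For $y_t$, split the difference as $Q'(h)(h_t-h'_t)+(Q'(h)-Q'(h'))h'_t$. The first part is small because $Q'(0)=0$, and the second by (6.3). Altogether,
$$\|\mathcal R(\zeta)-\mathcal R(\zeta')\|_{\mathbb F}\le\big(C_1\eta+C^\sharp(r+o(1))\big)\|\zeta-\zeta'\|_{\mathbb E},\tag{6.4}$$
with $C_1$ independent of $u^\sharp$.

Let $\mathcal T\zeta$ be the solution of (5.1) with data $\mathcal R(\zeta)$ and initial values $(v_0,h_0)$. The condition $B(h_0+Q(h_0))=0$ is Young's law for $h_0$.

Choose first $\eta$, then $r$, then $T$, so that $C_0$ times the constant in (6.4) is at most $\frac12$. By (6.2),
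$$\|\mathcal T(\zeta^1+(0,h_0))-\zeta^1\|_{\mathbb E}\le o(1)+C^\sharp\big(\|U_0-u_0\|_{1+2\delta,*}+\|h_0\|_{3/2+2\delta,*}\big).$$
So for small $T$, and for data close to $(u_0,0)$, the map $\mathcal T$ is a contraction of $\mathfrak B$ into itself. Its fixed point satisfies $B(h+Q(h))=0$ at all times, and is therefore a solution of class $\delta$. Lipschitz dependence follows from (6.4) and the local Lipschitz continuity of $\mathcal R$.

### 6.3 Uniqueness

Let $\zeta'$ be another solution of class $\delta$ with the same data. Then $\zeta'(0)=\zeta(0)$; when $\rho\equiv0$ this follows from the coercivity of the stationary problem.

Suppose the solutions agree on $[0,t_0]$. On $[t_0,t_0+\tau]$ their difference, including $h_t-h'_t$, vanishes at the initial time. The estimate (6.4) for this difference then uses only norms at the level $\sigma=\delta$.

As $\tau\to0$, the seminorms and $\mathbf L$ norms of both solutions tend to zero. Their supremum norms tend to the values at $t_0$, which are $O(\eta+r+o(1))$ for $v$ and $O(r+o(1))$ for $h$. So (6.4) holds on $[t_0,t_0+\tau]$, up to a fixed factor that we allow for when choosing $\eta$, $r$ and $T$. Proposition 5.1 then gives $\zeta=\zeta'$ on that interval. ∎

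## 7. Stability

Now $u^\sharp=0$ and $b=0$. Put $k_0=E''(0)$. On the half-line, redefine
$$\|f\|_{\mathbf H^a}=\|f(0)\|_{a+2\delta,*}+\|e^{\omega t}f\|_{H^s(\mathbb R_+;H_*^{a+\delta})},\qquad\|\ell\|_{\mathbf L}=\|e^{\omega t}\ell\|_{H^\varepsilon(\mathbb R_+;H^0_*)},$$
and define $\mathbb E$ and $\mathbb F$ as before. Consider
$$(v_t,w)_\rho+\mathfrak a(v,w)+k_0(h,\gamma w)+k(y,\gamma w)=\langle f,w\rangle+(\ell,w)_\rho,\qquad h_t=\gamma v.\tag{7.1}$$

**Proposition 7.1.** *Let $k_0\ge0$ on mean-zero functions, and let $\omega>0$ be small. If $\int h_0=0$ and $B(h_0+y(0))=0$, then (7.1) has a solution $(v,\xi+\tilde h)$ with $\xi\in\mathcal N$ and $B(\tilde h+y)=0$. It depends linearly on the data, and $\|(v,\tilde h)\|_{\mathbb E}+|\xi|$ obeys the bound of Proposition 5.1.*

*Proof. Large frequencies.* The resolvent problem for (7.1) at $\lambda$ is (4.2) at $\lambda+1$, with $v$ added to $\ell$, with $h$ added to $g$, and with $c\int h\,\gamma(\cdot)$ added to $f$. These additions are bounded by $C|\lambda|^{-1}$ times the left side of (4.3). So solvability and (4.3), starred and unstarred, hold for $\operatorname{Re}\lambda\ge-1$ and $|\lambda|$ large.

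*Poles.* Changing $\lambda$ perturbs the operator $X^\delta\to Y^\delta$ compactly. By the analytic Fredholm theorem its inverse is meromorphic in $\lambda$.

Let $(v,h)$ be in the kernel, with $\operatorname{Re}\lambda\ge0$ and $\lambda\ne0$. Then $\lambda h=\gamma v$ has mean zero, and
$$\lambda\|v\|_\rho^2+\mathfrak a(v,v)+\bar\lambda k_0(h,h)=0.$$
Hence $v=0$ and $h=0$. We can therefore choose $\omega<\frac12$ so that $0$ is the only pole in $\operatorname{Re}\lambda\ge-2\omega$. Away from this pole, Step 4 of Proposition 4.1 gives locally uniform starred bounds.

*The pole at zero.* Let $(\hat v,\hat h)$ solve the resolvent problem with data $\hat f$, $\ \hat\ell+v_0$, $\ g=h_0$ and $\hat y$. These data are holomorphic for $\operatorname{Re}\lambda>-\omega$. Also $\int\hat h=0$.

Suppose the Laurent series $\sum_j(v_j,h_j)\lambda^j$ at $0$ starts at $j=-p<0$. The leading equations are
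$$\gamma v_{-p}=0,\qquad\mathfrak a(v_{-p},w)+k_0(h_{-p},\gamma w)=0.$$
They give $v_{-p}=0$ and, by Lemma 3.1(c), $h_{-p}\in\mathcal N$. If $p\ge2$, the next equations give $\gamma v_{1-p}=h_{-p}$ and
$$\mathfrak a(v_{1-p},v_{1-p})=-k_0(h_{1-p},h_{-p})=0.$$
Then $h_{-p}=0$, a contradiction. So the pole is at most simple, with residue $(0,\xi)$ for some $\xi\in\mathcal N$. By Cauchy's formula, $\xi$ is bounded by the data. Elements of $\mathcal N$ are smooth and satisfy $B\xi=0$.

*Inversion.* When $\rho\equiv0$, define $v_0$ by the stationary equation at $t=0$. The function
$$(\hat v,\hat h)-\frac{(v_0,h_0)}{\lambda+1}-\frac{(0,\xi)}{\lambda(\lambda+1)}$$
is holomorphic in $\operatorname{Re}\lambda>-\omega$. For large $|\lambda|$, the reductions and estimates in the proof of Proposition 5.1 apply unchanged. They give the same weighted $L^2$ bounds, uniformly on vertical lines. For bounded $|\lambda|$ use the local bounds above. The Paley–Wiener theorem completes the proof. ∎

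**Proof of Theorem 2.** We seek $h=h_\xi+\tilde h$ with $(v,\tilde h,\xi)\in\mathbb E\times\mathcal N$. Given a small such triple, put $f=A(h)v$, take $\ell$ from (6.1), and put
$$y=Q(h)-Q(h_\xi)+e^{-t}\big(Q(h_0)-Q(h(0))\big).$$
Apply Proposition 7.1 with the initial values $M_{h_0}^{-1}U_0$ and $h_0-h_\xi+\xi$. Its hypotheses hold: $y(0)=Q(h_0)-Q(h_\xi)$, both $h_0$ and $h_\xi$ satisfy Young's law, $B\xi=0$, and all three functions have mean zero. This produces a new triple.

Each term of $f$, $\ell$, $y$ and $y_t$ is linear in one of
$$v,\quad v_t,\quad\tilde h,\quad\tilde h_t,\quad e^{-t}(h_0-h(0)).$$
Its coefficient is smooth and vanishes when the triple and $h_0$ do. Also $h_\xi-\xi=O(|\xi|^2)$.

Put the weight $e^{\omega t}$ on the linear factor and apply (T2) and (T3). On the ball of radius $r$, the map has Lipschitz constant $O(r+\epsilon_0)$, and it moves the origin by $O(\epsilon_0)$. For small $\epsilon_0$ it therefore has a fixed point of size $O(\epsilon_0)$.

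At the fixed point $h(0)=h_0$, so the last term of $y$ vanishes. Since $E'(h_\xi)\gamma w=0$, formula (3.1) gives
$$k_0(\xi+\tilde h,\gamma w)+k(y,\gamma w)=E'(h)\gamma w,\qquad B(h+Q(h))=B(\tilde h+y)=0.$$
So $U=Mv$ and $h$ solve (1.1). The decay follows from $H^s(\mathbb R_+)\subset L^\infty$, and uniqueness follows as in §6.3. ∎

**Proof of Corollary 3.** In the vessel, the second variation at the graph of $\zeta$ in the vertical direction $\psi$ is at least
$$\int(1+|\nabla\zeta|^2)^{-3/2}|\nabla\psi|^2+g\psi^2.$$
So $\mathcal N=\{0\}$.

Caps minimize $E$ at fixed volume [M, Chapter 19], so $k_0\ge0$ on mean-zero functions. Rescale to the unit sphere, with polar angle $0\le\phi\le\theta$. The second variation formula [RS] gives
$$k_0(h,h)=\int_\Sigma\big(|\nabla h|^2-(d-1)h^2\big)-\cot\theta\int_\Gamma h^2.$$
Elements of $\mathcal N$ solve $\Delta h+(d-1)h=\text{const}$, with $\partial_\phi h=h\cot\theta$ on $\Gamma$. Separate the rotational modes, or the even and odd parts if $d=2$.

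* In mode $0$, the regular solutions are spanned by $1-\cos\theta\cos\phi$ and $\cos\phi$. The first satisfies the boundary condition and the second does not. The first is positive, so this mode contributes nothing to $\mathcal N$.
* In mode $1$, the regular radial profile is $\sin\phi$. It gives the horizontal translations.
* In higher modes, the form is strictly larger than in mode $1$ with the same radial profile. So it is positive.

Hence $\mathcal N$ consists of the infinitesimal translations, and the translated caps form the family $h_\xi$. ∎

For three-dimensional energy-minimizing sessile drops under gravity, Yang [Y2] proved that $\mathcal N$ consists of the horizontal translations, provided the volume has nonzero derivative with respect to the pressure along the equilibrium branch. Theorem 2 therefore applies to those drops as well.

## References

[ABES] P. Auscher, S. Bortz, M. Egert, O. Saari, *Nonlocal self-improving properties: a functional analytic approach*, Tunis. J. Math. 1 (2019).

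[B] S. Bodea, *The motion of a fluid in an open channel*, Ann. Sc. Norm. Super. Pisa Cl. Sci. 5 (2006).

[FKB] M. Fricke, M. Köhne, D. Bothe, *A kinematic evolution equation for the dynamic contact angle and some consequences*, arXiv:1810.00830.

[GKLMS] M. V. Gnann, H. Knüpfer, K. M. Lam, N. Masmoudi, J. Sauer, *Stokes flow in a wedge with a moving contact point: well-posedness with a fixed contact angle and Navier slip*, arXiv:2611.22008.

[GT1] Y. Guo, I. Tice, *Stability of contact lines in fluids: 2D Stokes flow*, Arch. Ration. Mech. Anal. 227 (2018).

[GT2] Y. Guo, I. Tice, *Stability of contact lines in fluids: 2D Navier–Stokes flow*, J. Eur. Math. Soc. 26 (2024).

[GTWYZ] Y. Guo, I. Tice, L. Wu, X. Yang, Y. Zheng, *Global well-posedness of contact lines: 2D Navier–Stokes flow*, arXiv:2407.17895.

[GTY] Y. Guo, I. Tice, X. Yang, *Asymptotic stability of capillary surfaces in three dimensions*, arXiv:2611.40143.

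[M] F. Maggi, *Sets of Finite Perimeter and Geometric Variational Problems*, Cambridge University Press, 2012.

[RS] A. Ros, R. Souam, *On stability of capillary surfaces in a ball*, Pacific J. Math. 178 (1997).

[S] B. Schweizer, *A well-posed model for dynamic contact angles*, Nonlinear Anal. 43 (2001).

[Sh] I. Ya. Shneiberg, *Spectral properties of linear operators in interpolation families of Banach spaces*, Mat. Issled. 9 (1974).

[Wa] K. Watanabe, *Local well-posedness of incompressible viscous fluids in bounded cylinders with 90°-contact angle*, arXiv:2008.05617.

[Wi] M. Wilke, *Rayleigh–Taylor instability for the two-phase Navier–Stokes equations with surface tension in cylindrical domains*, arXiv:1703.05214.

[Y1] X. Yang, *Global well-posedness of sessile drop problem: 2D Navier–Stokes flow*, arXiv:2606.22384.

[Y2] X. Yang, *Linear stability and Jacobi kernels of three-dimensional sessile drops*, arXiv:2607.07024.
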